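# The quantization conjecture in arbitrary characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract**

Teleman proved that, over $\mathbb C$, the invariant cohomology of an ample line bundle on a smooth projective $G$-variety equals its cohomology on the GIT quotient. We extend the theorem to every characteristic and every reductive group. There is no condition on stabilizers or on unstable strata, and $F$-pure singularities are allowed. Invariants have to be derived, both in the cohomology and in the construction of the quotient. For smooth and strongly $F$-regular varieties with semistable points, we then determine exactly when the ordinary quotient can be used. Examples show that the more naive statements are false, including the characteristic $p$ statement in Teleman's paper.

**Contents**

0. Introduction
1. Removing the unstable strata
2. Vanishing of the unstable contributions
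3. A Hilbert–Mumford criterion for cohomology classes
4. Comparison with the quotient
5. Counterexamples

Appendix. Ind-complexes on quotient stacks

## 0. Introduction

Let a reductive group $G$ act on a projective variety $X$ with an ample equivariant line bundle $\mathcal L$, over an algebraically closed field $k$. Write $q:X^{\rm ss}\to X/\!/G$ for the GIT quotient. Suppose that $k=\mathbb C$, that $X$ has rational singularities and that $\mathcal L$ descends. Teleman [T] proved that
$$H^*(X;\mathcal L)^G=H^*(X/\!/G;\mathcal L).$$
This sharpens the conjecture of Guillemin and Sternberg [GS], whose Riemann–Roch form was proved in [M]. The argument rests on the description of each unstable stratum as an induced space $G\times^PY$.

In characteristic $p$ the left side must be replaced by the equivariant cohomology $H^*_G(X;\mathcal L)$, even when the action on $X^{\rm ss}$ is free (5.4). More seriously, the map from $G\times^PY$ to the stratum can be inseparable, and the stratum can then contribute cohomology.

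Our main result is that these contributions are exactly accounted for by deriving the invariants in the definition of the quotient. Put
$$\mathbf H=\bigoplus_{n,b\ge0}H^b_G(X;\mathcal L^n),\qquad X/\!/_hG=\operatorname{Proj}\mathbf H^{\rm ev}.$$
Here "ev" refers to $b$, and Proj is taken with respect to $n$. In characteristic zero, $X/\!/_hG$ is $X/\!/G$. In general, localizing the equivariant cochains of the powers of $\mathcal L$ defines groups $H^*(X/\!/_hG;\mathcal L^n)$; see (3.1). Theorem (4.1) states:

*If $X$ is smooth or $F$-pure, then $H^*_G(X;\mathcal L^n)=H^*(X/\!/_hG;\mathcal L^n)$ for all $n>0$.*

The equality also holds for $n=0$ under the hypothesis

$(*)$ $X$ is irreducible, it is smooth or strongly $F$-regular, and $X^{\rm ss}\neq\emptyset$.

The case $n=0$ forces $X/\!/_hG$ to be connected, and this yields a criterion for the ordinary quotient. Let $R^iq^G_*$ denote the derived functors of the invariant direct image. Corollary (4.3) states:

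*Assume $(*)$ and that $\mathcal L$ descends. Then $H^*_G(X;\mathcal L^n)\cong H^*(X/\!/G;\mathcal L^n)$ for all $n\ge0$ if and only if $R^{>0}q^G_*\mathcal O=0$.*

The condition involves only $X^{\rm ss}$. It holds when the action there is free, and more generally when closed semistable orbits have linearly reductive stabilizers, which is condition (L) of [T, §10]. There is a similar criterion for the semistable stack (4.2), and a version over $\mathbb Z$ (4.4).

The closest earlier statement is [T, Thm. 10.1]. Its part (a) asserts that $H^*_G(X;\mathcal L)=H^*_G(X^{\rm ss};\mathcal L)$ for smooth $X$ in any characteristic, and part (b) deduces the equality with $H^*(X/\!/G;\mathcal L)$ under (L). The argument assumes separable strata. Part (a) is false for binary quadratic forms in characteristic 2 (5.1), and part (b) can fail when the quotient is empty (5.2). For nonempty quotients, (b) follows from (4.3). It needs a new proof, because (L) does not imply separability (5.3).

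Teleman's theorem has been extended to derived categories in [HL1] and [BFK]. Halpern-Leistner [HL2] proves a version over any noetherian base for stacks with a $\Theta$-stratification. Separability is part of that notion, whereas GIT in characteristic $p$ supplies only a *weak* $\Theta$-stratification ([HL3]; cf. [He]). We know of no earlier quantization theorem covering that case.

Our method is to remove the maps $G\times^PY\to X$ rather than their images, using idempotent objects of the kind familiar in modular representation theory [Ri]. Sections 1 and 2 show that this removal does not change cohomology. Section 3 identifies what remains with $X/\!/_hG$. The theorems are deduced in Section 4, and Section 5 contains the examples.

*Notes.* (i) The weight count in Section 2 follows [T], and Lemma (2.1) is a form of the weight filtration of [HL1]. The convexity argument in (1.3) goes back to Kempf [Ke] and Kirwan [Ki]. Bounding weights of local cohomology by Frobenius comes from [HR]; compare also [DN].

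(ii) Section 3 depends on the finite generation theorem of Touzé and van der Kallen [TK]. It borrows from Špenko and Van den Bergh [SV] the idea of moving weights with Koszul complexes. The construction (3.1) is modelled on that of Greenlees [Gr] for finite groups.

## 1. Removing the unstable strata

In this section and the next, $k$ has characteristic $p>0$ and $G$ is connected. We use the conventions of the Appendix. In particular, $X_G$ denotes the quotient stack and all functors are derived.

Embed $X$, by a power of $\mathcal L$, in the space $\mathbb P$ of lines in a $G$-module $V$. Fix a maximal torus $T$ and a Borel subgroup $B\supset T$. Call the roots of $B$ positive and let $2\rho$ be their sum. Fix also a rational, Weyl-invariant inner product on weights.

For a nonzero rational weight $\gamma$, let $\bar Y_\gamma\subset\mathbb P$ be the linear space spanned by the weight spaces $V_\chi$ with $\langle\chi|\gamma\rangle\ge\|\gamma\|^2$. It is preserved by the parabolic $P_\gamma\supset T$ whose roots satisfy $\langle\alpha|\gamma\rangle\ge0$. The stack $\mathfrak Y_\gamma=(\bar Y_\gamma)_{P_\gamma}$ is projective over $\mathbb P_G$.

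For each nonempty set of weights of $V$, add the cone of positive roots to its convex hull, and take the point of least norm in the resulting polyhedron. These points are rational and dominant. List the distinct nonzero ones as $\beta_1,\dots,\beta_N$, with non-increasing norms. Using the objects of (A.3), put
$$\Phi_0=\mathcal O,\qquad \Phi_j=\Phi_{j-1}\otimes\Phi(\mathfrak Y_{\beta_j}),\qquad \Phi=\Phi_N .$$

(1.1) LEMMA. *$\Phi_{j-1}$ vanishes on $\mathfrak Y_\gamma$ if $\|\gamma\|>\|\beta_j\|$, and $\Phi$ vanishes on every $\mathfrak Y_\gamma$.*

*Proof.* We may assume that $\gamma$ is dominant and $\bar Y_\gamma\ne\emptyset$. The polyhedron attached to the weights of $\bar Y_\gamma$ lies in the half-space $\langle\,\cdot\,|\gamma\rangle\ge\|\gamma\|^2$. Its point of least norm is therefore some $\beta_i$ with $\|\beta_i\|\ge\|\gamma\|$, and $\bar Y_\gamma\subset\bar Y_{\beta_i}$. By (A.3.b), $\Phi_i$ vanishes on $(\bar Y_\gamma)_B$. Since $R\Gamma(P_\gamma/B;\mathcal O)=k$, it vanishes on $\mathfrak Y_\gamma$. □

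*A single stratum.* Fix $j$. Write $\beta=\beta_j$, $\bar Y=\bar Y_\beta$, and $P=P_\beta=LU$ with Levi factor $L\supset T$. Let $Z\subset\bar Y$ be spanned by the $V_\chi$ with $\langle\chi|\beta\rangle=\|\beta\|^2$. Put $Y=\bar Y-\bar Y_{(1+\varepsilon)\beta}$ for small $\varepsilon>0$. Linear projection makes $Y$ a vector bundle over $Z$, and defines a smooth morphism $\varphi:Y_P\to Z_L$.

The one-parameter subgroup $\mathbb T$ in the direction $-\beta$ is central in $L$ and fixes $Z$. Objects on $Z_L$ therefore split according to $\mathbb T$-weight. We normalize so that a character $\chi$ has $\mathbb T$-weight $-\langle\chi|\beta\rangle$. Along $Z$:

- $\mathcal O(1)$ and the normal bundle of $\bar Y$ have positive $\mathbb T$-weights.
- Functions on $U$ and on the fibers of $Y\to Z$ have nonnegative $\mathbb T$-weights, and only constants have weight zero.
- $\mathfrak g/\mathfrak p$ has positive $\mathbb T$-weights, with sum $\kappa:=\langle2\rho|\beta\rangle$.

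(1.2) *Local coordinates.* A point $z\in Z$ has a $\mathbb T$-invariant affine chart in $\mathbb P$ with homogeneous linear coordinates centered at $z$. Call $x_i$ those of negative weight and $y_i$ the others, so that $\bar Y=\{x=0\}$. Consider an invariant subvariety through $z$, with maximal ideal $\mathfrak m$ at $z$. An element of $\mathfrak m^2$ of negative weight lies in $\mathfrak m\cdot(x)$. By Nakayama's lemma, the ideal $(x)$ of the subvariety is generated near $z$ by any homogeneous functions of negative weight which span the negative part of $\mathfrak m/\mathfrak m^2$.

If $\gamma$ is close enough to $\beta$, then
$$\bar Y_\gamma\cap Y=\varphi^{-1}(\bar Y_\gamma\cap Z),\qquad P_\gamma=(P_\gamma\cap L)\,U .$$
Those $\gamma$ which also satisfy $\|\gamma\|>\|\beta\|$ give finitely many stacks $\mathfrak Z_\gamma=(\bar Y_\gamma\cap Z)_{P_\gamma\cap L}$, projective over $Z_L$. Let $\Psi$ be the tensor product of the $\Phi(\mathfrak Z_\gamma)$. It has $\mathbb T$-weight zero. The base change of $\mathfrak Z_\gamma$ along $\varphi$ is $(\bar Y_\gamma\cap Y)_{P_\gamma}$, so $\varphi^*\Psi$ vanishes on the latter.

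(1.3) LEMMA. *If $\beta'\ne\beta$ is rational and $\|\beta'\|\ge\|\beta\|$, then $\varphi^*\Psi$ vanishes on $(Y\cap\bar Y_{\beta'})_{P\cap P_{\beta'}}$.*

*Proof.* For small rational $\varepsilon>0$, put
$$\delta=(1-\varepsilon)\beta+\varepsilon\beta',\qquad c=(1-\varepsilon)\|\beta\|^2+\varepsilon\|\beta'\|^2,\qquad \gamma=c\,\delta/\|\delta\|^2.$$
Then $\bar Y\cap\bar Y_{\beta'}\subset\bar Y_\gamma$ and $P\cap P_{\beta'}\subset P_\gamma$. Strict convexity gives $\|\delta\|^2<c$, so $\|\gamma\|^2>c\ge\|\beta\|^2$. Finally, $\gamma\to\beta$ as $\varepsilon\to0$. □

We apply this to the incidence variety
$$I_{\beta'}=\{(y,gP_{\beta'}) : y\in g\bar Y_{\beta'}\}\subset Y\times G/P_{\beta'} .$$
The $P$-orbits on $G/P_{\beta'}$ are represented by Weyl group elements $w$. The part of $I_{\beta'}$ over the orbit of $w$ is smooth, and its quotient by $P$ is $(Y\cap\bar Y_{w\beta'})_{P\cap P_{w\beta'}}$. So $\varphi^*\Psi$ vanishes on that part whenever $\|\beta'\|\ge\|\beta\|$ and $w\beta'\ne\beta$.

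(1.4) LEMMA. *On $Y_P$, we have $\Phi_{j-1}\cong\varphi^*\Psi$.*

*Proof.* We show that both sides are isomorphic to their tensor product. By (1.1), $\Phi_{j-1}$ vanishes on the base change of each $\mathfrak Z_\gamma$. Flat base change and (A.3.c) give $\Phi_{j-1}\cong\Phi_{j-1}\otimes\varphi^*\Psi$.

For $i<j$, the restriction to $Y$ of the direct image of $\mathcal O$ from $\mathfrak Y_{\beta_i}$ is the direct image of a complex on $Y\times G/P_{\beta_i}$ supported on $I_{\beta_i}$. No $w\beta_i$ equals $\beta$, because $\beta_i$ and $\beta$ are distinct and dominant. By (A.2), tensoring with $\varphi^*\Psi$ kills this complex. Now (A.3.c) gives the other isomorphism. □

The next estimate takes the place of separability. Let $X'\subset\mathbb P$ be any smooth locally closed $G$-subvariety, and $\pi:X'_P\to X'_G$ the projection. Let $Z'$ be a component of $X'\cap Z$; it is smooth and $L$-invariant. Write $\eta(Z')$ for the sum of the positive $\mathbb T$-weights of $TX'$ along $Z'$.

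(1.5) LEMMA. *Let $\mathcal F$ be a perfect complex on $X'_P$ supported in $\bar Y$. If $\mathcal F|_{Z'}$ has $\mathbb T$-weights $\ge a$, then $\Psi\otimes(\pi_*\mathcal F)|_{Z'}$ has $\mathbb T$-weights $\ge a+\kappa$.*

*Proof.* By base change, $(\pi_*\mathcal F)|_{Z'}$ is the direct image of an $L$-equivariant perfect complex $\tilde{\mathcal F}$ on $Z'\times G/P$, supported in $I_\beta$. Let $o\in G/P$ be the base point. The other $P$-orbits have $w\beta\ne\beta$. Partition the support of $\tilde{\mathcal F}$ over these orbits into smooth $L$-invariant pieces. Then (1.3) and (A.2) show that $\Psi\otimes\tilde{\mathcal F}$ vanishes away from $Z'\times o$.

We may therefore replace $\tilde{\mathcal F}$ by its local cohomology along $Z'\times o$. Filtering by order of pole builds this from shifts of
$$\mathcal F|_{Z'}\otimes\det(\mathfrak g/\mathfrak p)\otimes\big(\mathrm{Sym}^m(\mathfrak g/\mathfrak p)^*\big)^*,\qquad m\ge0 .$$
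All of these have weights $\ge a+\kappa$. □

Let $i:\bar Y\to\mathbb P$ be the inclusion and $\omega=\det(\mathfrak g/\mathfrak p)^*$. By Grothendieck duality, the complex $\mathcal D$ attached to $\mathfrak Y_\beta$ in (A.3) is
$$\mathcal D=\pi_*(\omega\otimes i_*i^!\mathcal O)[\dim G/P].\tag{1.6}$$

(1.7) PROPOSITION. (a) *$\Psi\otimes\mathcal D|_Z$ has nonnegative $\mathbb T$-weights.*

(b) *If $\eta(Z')<\kappa$, then $\Psi$ vanishes on $Z'$.*

*Proof.* (a) The cohomology of $(i_*i^!\mathcal O)|_Z$ is the exterior algebra on the normal bundle of $\bar Y$, and $\omega$ has weight $-\kappa$. Apply (1.5) with $X'=\mathbb P$ and $a=-\kappa$.

(b) Take $\mathcal F=\mathcal O_{X'\cap\bar Y}$. By (1.2), its derived fiber at $z\in Z'$ is the exterior algebra on the negative part of $T^*_zX'$, so has weights $\ge-\eta(Z')$. By (1.5), $\Psi\otimes(\pi_*\mathcal F)|_{Z'}$ has positive weights. But the composite
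$$\mathcal O_{Z'}\to(\pi_*\mathcal F)|_{Z'}\to\mathcal F|_{Z'}\to\mathcal O_{Z'}$$
is the identity. So $\Psi|_{Z'}$, of weight zero, is a retract of an object with positive weights. □

## 2. Vanishing of the unstable contributions

We keep the notation of Section 1.

(2.1) LEMMA. *Let $\mathcal G$ be perfect on $Y_P$. If $\Psi\otimes\mathcal G|_Z$ has positive $\mathbb T$-weights, then $R\Gamma_P(Y;\varphi^*\Psi\otimes\mathcal G)=0$.*

*Proof.* The Hochschild complex of $U$ shows that $\varphi_*\mathcal O$ has nonnegative weights, with weight zero part $\mathcal O_Z$. Hence
$$R\mathrm{Hom}(\varphi^*\mathcal A,\varphi^*\mathcal A')=R\mathrm{Hom}(\mathcal A,\mathcal A')$$
for perfect $\mathcal A,\mathcal A'$ on $Z_L$ of pure weights $a\le a'$. This is zero when $a<a'$. In any finite extension of such pull-backs, we can therefore order the terms by weight and merge those of equal weight.

Now $\mathcal G$ is such an extension. Indeed, its cohomology sheaves extend to $\bar Y$. There Beilinson's resolution builds them from the $\mathcal O(n)$ tensored with $P$-modules, and $P$-modules are filtered by $L$-modules.

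Thus $\mathcal G$ has a finite filtration with quotients $\varphi^*\mathcal G_a$, one for each weight $a$. Restricting to $Z$ identifies $\mathcal G_a$ with the weight $a$ summand of $\mathcal G|_Z$. Its contribution is $R\Gamma_L(Z;\Psi\otimes\mathcal G_a\otimes\varphi_*\mathcal O)$. For $a\le0$ this vanishes by hypothesis. For $a>0$ it vanishes because there are no $\mathbb T$-invariants. □

Call a perfect complex $\mathcal F$ on $\mathbb P_G$ *adapted* if, for every $j$, the object $\Psi\otimes(i^!\mathcal F)|_Z$ has $\mathbb T$-weights $>\kappa$.

(2.2) PROPOSITION. *If $\mathcal F$ is adapted, then $R\Gamma_G(\mathcal F)\to R\Gamma_G(\Phi\otimes\mathcal F)$ is an isomorphism.*

*Proof.* By (A.3.a), it suffices to show that $R\Gamma_G(\Phi_{j-1}\otimes\mathcal D^{\otimes(m+1)}\otimes\mathcal F)=0$ for all $j$ and all $m\ge0$. By (1.6), this is a shift of
$$R\Gamma_P(\bar Y;\Phi_{j-1}\otimes\mathcal G),\qquad\mathcal G=\mathcal D^{\otimes m}\otimes\omega\otimes i^!\mathcal F .$$
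By (1.1), $\Phi_{j-1}$ vanishes on $\bar Y-Y$, so (A.2) lets us replace $\bar Y$ by $Y$. There $\Phi_{j-1}=\varphi^*\Psi$, by (1.4). By (1.7.a) and the hypothesis, $\Psi\otimes\mathcal G|_Z$ has positive weights. Apply (2.1). □

*Frobenius splittings.* Recall that a local ring $R$ of $X$ is *$F$-pure* if $R\to F_*R$ splits. It is *strongly $F$-regular* if it is a domain and each $g\neq0$ is sent to $1$ by some $R$-linear map $F^e_*R\to R$, with $e>0$. Regular rings have both properties, and strong $F$-regularity passes to completions of these rings [HH].

(2.3) LEMMA. *Let $X$ be $F$-pure and $d=1$, or strongly $F$-regular and $d=2$. Then $X$ has a finite partition into smooth irreducible locally closed $G$-subvarieties $X'$, each with an integer $e>0$, such that:*

(i) *all orbits in $X'$ have the same dimension;*

(ii) *if $(R,\mathfrak m)$ is the local ring of $X$ at a closed point of $X'$, and $J$ is the ideal of $X'$, then $J/J^2$ is free over $R/J$;*

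(iii) *every $g\in R$ outside $J^d+\mathfrak m^{[p^e]}$ is sent to a unit by some $R$-linear map $F^e_*R\to R$.*

*Proof.* The conditions are $G$-invariant. By noetherian induction it suffices to verify them at general closed points of an irreducible invariant subvariety. Only (iii) needs proof.

Let $R$ now be an affine coordinate ring and $J$ the prime ideal of the subvariety. Put
$$I_e=\{r\in R:\phi(r)\in J\text{ for all }\phi\in\mathrm{Hom}_R(F^e_*R,R)\}.$$
By $F$-purity, these ideals decrease with $e$ and are proper in $R_J$. In the strongly $F$-regular case, their extensions to the completion of $R_J$ have zero intersection. Chevalley's lemma then gives $I_eR_J\subset J^2R_J$ for large $e$. In both cases, we may fix $e$ and shrink $\operatorname{Spec}R$ so that $I_e\subset J^d$.

Generators $\phi_1,\dots,\phi_l$ of $\mathrm{Hom}_R(F_*^eR,R)$ define an injection of $R/J$-modules $F^e_*(R/I_e)\to(R/J)^l$. Shrink again so that its cokernel is free. It then stays injective modulo any maximal ideal $\mathfrak m\supset J$. So if $g\notin I_e+\mathfrak m^{[p^e]}$, some $\phi_i(g)$ lies outside $\mathfrak m$. □

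(2.4) PROPOSITION. *As a sheaf on $\mathbb P$, $\mathcal L^n$ is adapted if $X$ is $F$-pure and $n>0$, or if $(*)$ holds and $n=0$.*

*Proof.* Fix $j$, a piece $X'$ of (2.3), a component $Z'$ of $X'\cap Z$ and a closed point $z\in Z'$. Put $\eta=\eta(Z')$.

CLAIM. *The derived fiber of $i^!\mathcal O_X$ at $z$ has $\mathbb T$-weights $\ge\eta$. Under $(*)$, the weights are $>\eta$.*

Granting this, the fiber of $i^!\mathcal L^n$ has weights $>\eta$ in both cases. The summands of $(i^!\mathcal L^n)|_Z$ of weight $\le\kappa$ are therefore supported on those $Z'$ with $\eta(Z')<\kappa$. By (1.7.b) and (A.2), $\Psi$ kills them, as required.

To prove the claim, use the chart (1.2). Let $A$ be the graded coordinate ring of $X$ there, with the weight zero functions not vanishing at $z$ inverted. The weights of the local cohomology $H^*_{(x)}(A)$ are bounded below, as one sees from a finite graded free resolution over $k[x,y]$. Let $a$ be the least of them. The fiber in question is the tensor product of $R\Gamma_{(x)}A$ with the Koszul complex of $y$ and the dual Koszul complex of $x$. Both Koszul complexes have generators of nonnegative weight, so the fiber has weights $\ge a$.

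Let $g\in A$ be homogeneous and outside $J^d+\mathfrak m^{[p^e]}$. The values $\phi(g)$ form a homogeneous ideal. By (2.3.iii) it is not contained in $\mathfrak m$, so it equals $A$. Hence $r\mapsto gr^{p^e}$ is a split injection $A\to F^e_*A$. It induces an injection on $H^*_{(x)}(A)$, carrying weight $a$ to weight $p^ea+\operatorname{wt}(g)$. Minimality of $a$ gives
$$a\ge-\operatorname{wt}(g)/(p^e-1).\tag{2.5}$$
Choose homogeneous $t_1,\dots,t_s\in A$ giving a basis of the negative part of $T^*_zX'$. Their weights add up to $-\eta$. Taking $g=(t_1\cdots t_s)^{p^e-1}$ yields $a\ge\eta$.

Now assume $(*)$ and take $d=2$. Suppose that there is a homogeneous $t_0\in J-\mathfrak mJ$ of negative weight. Extend $t_1,\dots,t_s$ to a lift of a coordinate system on $X'$. By (2.3.ii), $\hat R/J^2$ is free over the power series ring in these coordinates, with a basis containing $t_0$. The image of $\mathfrak m^{[p^e]}$ in it is generated by the $p^e$-th powers of the coordinates. So (2.5) applies to $t_0(t_1\cdots t_s)^{p^e-1}$ and gives $a>\eta$.

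It remains to find $t_0$. If there is none, then $t_1,\dots,t_s$ span the negative part of $\mathfrak m/\mathfrak m^2$. By (1.2),
$$\dim_z(X\cap\bar Y)\ge\dim X-s.$$
Let $U^-$ be the unipotent group opposite to $U$. The Białynicki-Birula cell $Y^-=X'\cap\{y=0\}$ has dimension $s$, is preserved by $U^-$, and meets $\bar Y$ only at $z$. Its points have $z$ in their $\mathbb T$-orbit closures. By (2.3.i) they lie in $Gz$, and hence in the $\mathbb T$-invariant open neighborhood $U^-Pz$ of $z$ in $Gz$. Since $Pz\subset\bar Y$, it follows that $Y^-=U^-z$.

The fiber over $z$ of the action map $U^-\times(X\cap\bar Y)\to X$ is thus the stabilizer of $z$ in $U^-$, which has dimension $\dim U^--s$. Counting dimensions shows that the map is dominant. But its image consists of unstable points, contradicting $(*)$. □

## 3. A Hilbert–Mumford criterion for cohomology classes

We use the following theorem of Touzé and van der Kallen [TK, Thms. 1.1, 1.5]. *If a reductive group $G$ acts on a finitely generated commutative algebra $A$, and compatibly on a finite $A$-module $M$, then $H^*(G;A)$ is a finitely generated algebra and $H^*(G;M)$ is a noetherian module over it.*

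Put $S=\mathrm{Sym}\,V^*$. It follows that $\mathbf H$ is finite over $H^*(G;S)$, which is the ring $\mathbf H$ of $(\mathbb P,\mathcal O(1))$.

(3.1) *Cohomology over $X/\!/_hG$.* Here $G$ may be disconnected. A class $u\in H^b_G(X;\mathcal L^n)$, with $b$ even and $n>0$, is a map $\mathcal O\to\mathcal L^n[b]$. Let $\mathcal O[u^{-1}]$ be the colimit of its iterates. For a finite family $u=(u_1,\dots,u_r)$, put
$$\mathcal K_m=\bigotimes_i\mathrm{fib}(u_i^m),\qquad\mathcal E_u=\bigotimes_i\mathrm{fib}\big(\mathcal O\to\mathcal O[u_i^{-1}]\big)=\operatorname*{colim}_m\mathcal K_m .$$
The cone $\mathcal C_u$ of $\mathcal E_u\to\mathcal O$ is the total Čech complex
$$\bigoplus_i\mathcal O[u_i^{-1}]\to\bigoplus_{i<j}\mathcal O[(u_iu_j)^{-1}]\to\cdots.$$
Call the family *covering* if it has no common zero on $X/\!/_hG$. In that case, define
$$H^*(X/\!/_hG;\mathcal L^n)=H^*_G(X;\mathcal C_u\otimes\mathcal L^n).$$

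This does not depend on the covering family. Each element of $\bigoplus_nH^*_G(\mathcal E_u\otimes\mathcal L^n)$ is killed by a power of every $u_i$, hence by a power of any further class $v$. So adjoining $v$ changes nothing.

The Čech filtration gives a spectral sequence
$$E_2^{a,b}=H^a\big(X/\!/_hG;\widetilde{\mathbf H}(n)\big)^b\ \Rightarrow\ H^{a+b}(X/\!/_hG;\mathcal L^n).\tag{3.2}$$
Its $E_2$ term is ordinary coherent cohomology, and the superscript $b$ refers to the cohomological grading of $\mathbf H$.

For the rest of the section, $G$ is connected and $p>0$.

(3.3) PROPOSITION. *For a covering family $u$ on $\mathbb P$, there is an isomorphism $\mathcal C_u\cong\Phi$, compatible with the maps from $\mathcal O$.*

*Proof.* For $n>0$, the $P$-module $H^0(\bar Y;\mathcal O(n))$ has positive $\mathbb T$-weights, so it has no cohomology. Each $u_i$ therefore restricts to zero on each $\mathfrak Y_{\beta_j}$, and $\mathcal C_u$ vanishes there. By (A.3.c), $\mathcal C_u\cong\mathcal C_u\otimes\Phi$.

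It remains to show that $\Phi\otimes\mathcal E_u=0$. Each $\mathcal K_m$ is a finite extension of twists and shifts of $\mathcal K=\mathcal K_1$, so we need $\Phi\otimes\mathcal K=0$. Put
$$\mathcal F=\mathcal K\otimes\mathcal K^\vee,\qquad\mathcal N=\Phi\otimes\mathcal F.$$
It suffices to prove that $R\Gamma_G(\mathcal N)=0$. Indeed, the map $\mathcal K\to\Phi\otimes\mathcal K$ is then zero, while by (A.3) it becomes an isomorphism after tensoring with $\Phi$.

Write $\nabla(\nu)$ and $\Delta(\nu)$ for the induced module and the Weyl module of highest weight $\nu$.

*Step 1. There is an $\varepsilon>0$ such that $R\Gamma_G(\mathcal N(n)\otimes\Delta(\nu))=0$ for all large $n$ and all dominant $\nu$ with $\|\nu\|\le\varepsilon n$.*

The algebra $\bigoplus_\nu\nabla(\nu)$ of functions on $G$ modulo a maximal unipotent subgroup is finitely generated [Gro]. By [TK],
$$M=\bigoplus_{n\ge0,\ \nu}H^*_G\big(\mathbb P;\mathcal F(n)\otimes\nabla(\nu)\big)$$
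is a finite module over the finitely generated algebra $\mathbf R=H^{\rm ev}(G;S\otimes\bigoplus_\nu\nabla(\nu))$. Each $u_i^2$ kills $M$. So $M$ has a finite filtration by shifts of domains $\mathbf R/\mathfrak q$, where $\mathfrak q$ is multihomogeneous and contains the $u_i$.

The degrees $(n,\nu)$ occurring in such a domain form a finitely generated monoid. As $u$ is covering, this monoid contains no $(n,0)$ with $n>0$. The closed cone that it spans therefore misses $(1,0)$. Hence $M_{n,\nu}=0$ in a range of the stated form.

The $\mathbb T$-weights of $i^!\mathcal F(n)\otimes\nabla(\nu)$ on $Z$ are at least $n\|\beta\|^2-\|\nu\|\|\beta\|$ minus a constant. After shrinking the range, $\mathcal F(n)\otimes\nabla(\nu)$ is therefore adapted, and (2.2) gives $R\Gamma_G(\mathcal N(n)\otimes\nabla(\nu))=0$. Lower dominant weights have smaller norm. By induction, the same vanishing holds for the simple modules in the range, and then for the Weyl modules.

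*Step 2. There is a constant $C$ with the following property. If $R\Gamma_G(\mathcal N(n)\otimes\Delta(\nu))\ne0$, then the same holds for some $(n',\nu')$ with $n'>n$ and $\|\nu'+\rho\|^2\le\|\nu+\rho\|^2+C$.*

We need two facts about induction from $B$. By Kempf vanishing and Serre duality, $R\mathrm{Ind}_B^G\,k_{\nu+2\rho}$ is a shift of $\Delta(\nu)$. By the strong linkage principle [J, II.6.13], the highest weight $\nu'$ of any composition factor of $R^*\mathrm{Ind}_B^G\,k_\mu$ satisfies $\|\nu'+\rho\|\le\|\mu-\rho\|$. So $R\mathrm{Ind}_B^G\,k_\mu$ is a finite extension of shifts of Weyl modules $\Delta(\nu')$ obeying this bound.

By the first fact, $R\Gamma_B(\mathcal N(n)\otimes k_{\nu+2\rho})\ne0$. Let $V'\subset V$ be the $B$-submodule spanned by the $V_\chi$ with $\langle\chi|\nu+\rho\rangle>0$. Then $\mathbb P(V')$ is empty, or equals $\bar Y_\gamma$ for a small positive multiple $\gamma$ of $\nu+\rho$. By (1.1) and (A.2), $\Phi$ kills the Koszul complex
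$$\mathcal O\to(V/V')(1)\to\Lambda^2(V/V')(2)\to\cdots$$
on $\mathbb P_B$. Consequently
$$R\Gamma_B\big(\mathcal N(n+l)\otimes k_{\nu+2\rho+\chi}\big)\ne0$$
for some $l\ge1$ and some weight $\chi$ of $\Lambda^l(V/V')$.

Since $\langle\chi|\nu+\rho\rangle\le0$, we have $\|\nu+\rho+\chi\|^2\le\|\nu+\rho\|^2+C$, where $C$ bounds the squared norms of the weights of $\Lambda^\bullet V$. The second fact now supplies $\nu'$, with $n'=n+l$.

*Conclusion.* Suppose that $R\Gamma_G(\mathcal N)\ne0$, and iterate Step 2 starting from $(0,0)$. We obtain non-vanishing at pairs with $n\to\infty$ and $\|\nu\|=O(\sqrt n)$. This contradicts Step 1. □

## 4. Comparison with the quotient

Now $k$ has any characteristic, and $G$ is any reductive group, possibly disconnected.

(4.1) THEOREM. *Let $X$ be smooth or $F$-pure. The natural map*
$$H^*_G(X;\mathcal L^n)\to H^*(X/\!/_hG;\mathcal L^n)$$
*is an isomorphism for every $n>0$, and also for $n=0$ if $(*)$ holds. In particular, the spectral sequence* (3.2) *then converges to $H^*_G(X;\mathcal L^n)$.*

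*Proof.* In characteristic zero, invariant sections provide a covering family, and the statement is [T, 2.11.a]. Let $p>0$ and choose a covering family $u$ on $\mathbb P$. By finiteness, it restricts to a covering family on $X$. For connected $G$, combine (2.2), (2.4) and (3.3).

In general, $H^*(G^\circ;S)=H^*(G;S\otimes k[G/G^\circ])$ is finite over $H^*(G;S)$, so $u$ is also covering for the identity component $G^\circ$. Thus $R\Gamma_{G^\circ}(\mathcal E_u\otimes\mathcal L^n)=0$ for all $n$ in the stated range.

The $u_i$ act nilpotently on $\mathcal K_m$, so $\mathcal K_m\cong\mathcal K_m\otimes\mathcal E_u$. Moreover, $\mathcal K_m$ is a finite extension of shifts of nonnegative powers of $\mathcal L$. Hence $R\Gamma_{G^\circ}(\mathcal K_m\otimes\mathcal L^n)=0$. The Hochschild–Serre spectral sequence gives the same vanishing for $G$. Now pass to the colimit over $m$. □

*The ordinary quotient.* The following criterion makes no reference to unstable points.

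(4.2) THEOREM. *Assume $(*)$. If $R^iq^G_*\mathcal O=0$ for all large $i$, then restriction*
$$H^*_G(X;\mathcal L^n)\to H^*_G(X^{\rm ss};\mathcal L^n)$$
*is an isomorphism for all $n\ge0$. For connected $G$, the converse holds.*

*Proof.* Choose invariant sections $s_1,\dots,s_r$ of some $\mathcal L^d$ whose non-vanishing loci $X_{s_i}$ cover $X^{\rm ss}$. Then $\mathcal C_s$ is the direct image of $\mathcal O$ from $X^{\rm ss}$. The part of $\mathbf H[s_i^{-1}]$ with $n=0$ is $H^*_G(X_{s_i};\mathcal O)$, the space of sections of $R^*q^G_*\mathcal O$ over an affine open set. Complete the $s_i$ to a covering family by classes $v_j$ of positive cohomological degree.

By hypothesis, each $v_j$ is nilpotent in each $\mathbf H[s_i^{-1}]$, so $s_iv_j$ is nilpotent in $\mathbf H$. The Čech complex therefore splits as $\mathcal C_s\oplus\mathcal C_v$. Theorem (4.1), with $n=0$, gives
$$k=H^0_G(X;\mathcal O)=H^0_G(X^{\rm ss};\mathcal O)\oplus H^0_G(X;\mathcal C_v).$$
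The first summand is nonzero, so the second vanishes. But the unit of $\mathbf H[v_j^{-1}]$ lies in the image of the second. Hence every $v_j$ is nilpotent. The $s_i$ alone are therefore covering, and (4.1) gives the isomorphisms.

Conversely, let $G$ be connected. A finite-dimensional $G$-module has cohomology in only finitely many degrees, since the $\nabla(\nu)$ are acyclic and generate all such modules. If the restriction maps are isomorphisms, there is thus a $b_0$ with
$$H^{>b_0}_G(X^{\rm ss};\mathcal L^{md})=0\qquad(0\le m<r).$$
The Koszul complex of the $s_i$ is exact on $X^{\rm ss}$. It resolves each power of $\mathcal L^d$ on the left by sums of the preceding $r$ powers. So the vanishing holds for all $m\ge0$. Inverting the $s_i$ gives $R^{>b_0}q^G_*\mathcal O=0$. □

(4.3) COROLLARY. *Assume $(*)$, and that $\mathcal L$ descends to $X/\!/G$. The following are equivalent:*

(a) $R^{>0}q^G_*\mathcal O=0$;

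(b) *$H^*_G(X;\mathcal L^n)\cong H^*(X/\!/G;\mathcal L^n)$ for all $n\ge0$;*

(c) *$H^{>0}(G;H^0(X;\mathcal L^n))=0$ for all large $n$.*

*When they hold, the isomorphisms in* (b) *are induced by pulling back both sides to $X^{\rm ss}$.*

*Proof.* Theorem (4.2) and the Leray spectral sequence give (a)⇒(b). Serre vanishing on $X$ and on $X/\!/G$ gives (b)⇒(c). Inverting invariant sections gives (c)⇒(a). □

(4.4) COROLLARY. *Let $G$ be a reductive group scheme over an excellent Dedekind domain, such as $\mathbb Z$. Let $X$ be a smooth projective $G$-scheme, with an ample equivariant $\mathcal L$. Assume that the geometric fibers are connected and contain semistable points, and that $R^iq^G_*\mathcal O=0$ for large $i$. Then $H^*_G(X;\mathcal L^n)=H^*_G(X^{\rm ss};\mathcal L^n)$ for all $n\ge0$.*

*Proof.* Semistability commutes with base change [S]. So do the Čech–Hochschild complexes that compute equivariant cohomology, and their terms are flat. By universal coefficients, the hypothesis of (4.2) holds on every geometric fiber. The cone of the restriction map is therefore acyclic on every fiber. The generic fiber shows that its cohomology is torsion, and the closed fibers show that it is torsion-free. □

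(4.5) *Remark.* Let $G$ be connected. The Euler characteristic of $H^*(G;\nabla(\nu))$ is $1$ for $\nu=0$, and $0$ otherwise. Under the conditions of (4.3), $\chi(X/\!/G;\mathcal L^n)$ is therefore the coefficient of the trivial character when $\sum(-1)^iH^i(X;\mathcal L^n)$ is expanded in Weyl characters. This is the Riemann–Roch form of the Guillemin–Sternberg conjecture in characteristic $p$.

## 5. Counterexamples

Let $W$ be the standard representation of $SL_2$, and $W^{(1)}$ its Frobenius twist.

(5.1) *The semistable stack can give the wrong answer.* Let $p=2$ and $G=SL_2$. Let $X=\mathbb P^2$ be the space of forms $ax^2+bxy+cy^2$, with $\mathcal L=\mathcal O(1)$. The coefficient $b$ is invariant, and $X^{\rm ss}=\{b\ne0\}=G/N(T)$. Hence
$$H^i_G(X^{\rm ss};\mathcal L^n)=H^i(\mathbb Z/2;k)=k\qquad\text{for all }i\ge0.$$
On the other hand, $H^*_G(X;\mathcal L^n)$ is finite-dimensional. This contradicts [T, 10.1.a]. The unstable stratum is the line $\ell=\mathbb P(W^{(1)})$, onto which $G/B$ maps by Frobenius.

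Theorem (4.1) can be seen directly in this example. The Frobenius kernel satisfies $G_1/\mu_2\cong\alpha_2^2$, so $H^*(G_1;k)=(\mathrm{Sym}\,W)^{(1)}$, generated in degree 1. The group $H^j(G;\mathrm{Sym}^iW\otimes\mathrm{Sym}^nW)$ is $k$ when $j=0$ and $i=n$, and is zero otherwise [J, II.4.13]. By Hochschild–Serre, the ring $\mathbf H$ of $\ell$ is $k[v]$, with $v\in H^1_G(\ell;\mathcal L)$.

The class $v$ lifts to $X$, since $H^2_G(X;\mathcal O)=0$. It follows that the ring $\mathbf H$ of $X$ is $k[b,v]$. So $X/\!/G$ is a point, while $X/\!/_hG$ is a projective line. For $n\ge0$, both sides of (4.1) are the space of forms of degree $n$ in $b$ and $v$.

(5.2) *Semistable points are needed in* (4.2) *and* (4.3). The line $\ell$ has none, so condition (L) holds vacuously. Yet $H^n_G(\ell;\mathcal L^n)=k$ for all $n\ge0$. In characteristic zero, an empty quotient forces vanishing for $n>0$.

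(5.3) *Condition* (L) *allows inseparable strata.* For any $p$, let $G=SL_2\times\mathbb G_m$ act on $X=\mathbb P(W\oplus W\oplus W^{(1)})$. Let $\mathbb G_m$ have weights $-1,-1,p+1$ on the three summands. The invariant
$$\det(w_1,w_2)\,\det(w_1^{(1)},w_3)^2$$
shows that $X^{\rm ss}\ne\emptyset$.

If $\det(w_1,w_2)=0$, the point is destabilized by a conjugate of the rational cocharacter $(1,t)$, for $p/(p+1)<t<1$. So $w_1,w_2$ form a basis at every semistable point, and the stabilizer there lies in the center $\mu_2\times\mathbb G_m$. Thus (L) holds and (4.2) applies. But the closed stratum $\mathbb P(W^{(1)})$ is again the image of $G/B$ under Frobenius.

(5.4) *Plain invariants fail even for free actions.* Let $p=2$. Take a connected étale double cover of a smooth projective curve $C$ of genus $\ge2$. Let $E$ be the direct image of its structure sheaf, so that $\det E=\mathcal O$. Put
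$$X=\operatorname{Proj}_C\mathrm{Sym}(W\otimes E),\qquad\mathcal L=\mathcal O(2)\otimes\omega_C,\qquad G=PGL_2 .$$
Pulling back to the cover shows that $\mathcal L$ is ample. The semistable locus is a principal $G$-bundle over $C$, and $\mathcal L$ descends to $\omega_C$. So $H^1(X/\!/G;\mathcal L)=k$.

By Serre duality on $C$, $H^1(X;\mathcal L)$ is the space of coinvariants of $\mathrm{Sym}^2(W\oplus W)$ under the exchange of the summands. This is $\mathrm{Sym}^2W\oplus\mathrm{Sym}^2W$, which has no $G$-invariants. Hence $H^1(X;\mathcal L)^G=0$.

## Appendix. Ind-complexes on quotient stacks

(A.1) *Conventions.* Let a smooth linear group $H$ act on a quasi-projective variety $X$. An *object on $X_H$* is an object of the ind-completion of the dg category of equivariant perfect complexes. When $X$ is smooth, the perfect complexes are the bounded coherent ones. By construction, $R\Gamma_H=R\mathrm{Hom}(\mathcal O,-)$ commutes with colimits. This can fail in the ordinary derived category in characteristic $p$, which is why we ind-complete.

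Pull-back along a morphism $g$ preserves perfect complexes, and these are compact and dualizable. Its right adjoint $g_*$ therefore commutes with colimits and satisfies the projection formula.

A bounded-below quasi-coherent complex defines an object, through the functor it represents on perfect complexes. This respects triangles, direct images, tensor products with perfect complexes, and filtered unions of sheaves.

We say that $\mathcal N$ *vanishes on* $\mathfrak Y$, for $g:\mathfrak Y\to X_H$, if $g^*\mathcal N=0$. By the projection formula, $\mathcal N\otimes g_*(-)$ is then zero. If moreover $g_*\mathcal O=\mathcal O$, then $\mathcal N=0$.

(A.2) LEMMA. *Let $X$ be smooth and $H$ connected. Let $C$ be a closed invariant subset, covered by finitely many smooth invariant locally closed subvarieties on which $\mathcal N$ vanishes. Then $\mathcal N\otimes\mathcal G=0$ for every bounded quasi-coherent complex $\mathcal G$ supported in $C$.*

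*Proof.* Use noetherian induction on $C$. By filtering and taking unions, we may assume that $\mathcal G$ is a coherent sheaf on the reduced scheme $C$. Choose a nonempty smooth invariant open subset $C'\subset C$ contained in one of the given subvarieties. The direct image of the sheaf $\mathcal G|_{C'}$ is killed by $\mathcal N$. The cone of the map from $\mathcal G$ to this direct image is supported in $C-C'$, so it is killed by induction. □

(A.3) *Removing a morphism* (cf. [Ri], [MNN, §3]). Let $g:\mathfrak Y\to X_H$ be a projective morphism of smooth quotient stacks. Then $\mathcal Q=g_*\mathcal O$ is perfect. Let $\mathcal D=\mathcal Q^\vee$, and let $\mathcal B$ be the cone of the map $\mathcal D\to\mathcal O$ dual to the unit. Define
$$\Phi(\mathfrak Y)=\operatorname{colim}\big(\mathcal O\to\mathcal B\to\mathcal B^{\otimes2}\to\cdots\big).$$
It has the following properties.

(a) *The fiber of $\mathcal O\to\Phi(\mathfrak Y)$ is built from the $\mathcal D^{\otimes m}$, $m\ge1$, by shifts, extensions and colimits.* Indeed, the successive maps have fibers $\mathcal B^{\otimes m}\otimes\mathcal D$.

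(b) *$\Phi(\mathfrak Y)$ vanishes on $\mathfrak Y$.* The counit splits $\mathcal O\to g^*\mathcal Q$, so the map $\mathcal O\to g^*\mathcal B$ is zero.

(c) *If $\mathcal N\otimes\mathcal Q=0$, then $\mathcal N\cong\mathcal N\otimes\Phi(\mathfrak Y)$. The same holds for the pull-backs of $\mathcal Q$ and $\Phi(\mathfrak Y)$ along any morphism.* This follows from (a), since $\mathcal D$ is a retract of $\mathcal D\otimes\mathcal Q\otimes\mathcal D$.
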